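\documentclass{compositio}

\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\ver}{\mathsf{v}}
\newcommand{\hor}{\mathsf{h}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\qu}{qu}

\begin{document}
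\title{On outer automorphisms of the Weyl skew field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the outer automorphism group of the first Weyl skew field is the quotient of the group of birational symplectomorphisms of the plane by a single relation.
\end{abstract}

\maketitle

\section{Introduction}
By the work of J.~Dixmier (\cite{Dix}) and L.~Makar-Limanov (\cite{ML}), the automorphism group of the first Weyl algebra is isomorphic to the group of polynomial symplectomorphisms of the plane. A.~Belov-Kanel and M.~Kontsevich (\cite{BK}) conjectured that this agreement between an algebra and its classical limit persists in every dimension. Kontsevich (\cite{Kon}) also proposed a birational version, for tori, in which birational symplectomorphisms give rise to outer automorphisms of a skew field. In the case of the quantum plane the automorphisms of that skew field were studied in \cite{AD} and \cite{AC}.

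The passage from the Weyl algebra, with generators $x$ and $y=d/dx$, to its skew field of fractions $D$ brings in inner automorphisms. Conjugation by $x$ is given by the formula
\[
\tau\colon x\mapsto x,\quad y\mapsto y+\frac1x ,
\]
and the same formula defines a non-trivial element of the group $G$ of birational transformations of the plane which preserve $dy\wedge dx$. Our aim is to find the exact relationship between $G$ and $\Out(D)$. It turns out that $\tau$ accounts for the entire difference.

Our main result (Theorem \ref{thm: main}) is an exact sequence
\[
1\to\langle\!\langle\tau\rangle\!\rangle\to G\xrightarrow{\ Q\ }\Out(D)\to 1 ,
\]
where $\langle\!\langle\tau\rangle\!\rangle$ is the normal closure of $\tau$. The homomorphism $Q$ sends each \emph{elementary transformation} (a twist $y\mapsto y+r(x)$, a M\"obius change of the variable $x$, or the Fourier transform) to the automorphism of $D$ given by the same formula. Thus, every classical relation among elementary transformations holds in $D$ up to an inner automorphism. Conversely, every relation in $\Out(D)$ follows from the classical ones together with $\tau=1$. The literal birational analogue of the theorem of Dixmier and Makar-Limanov fails: $\Out(D)$ is not isomorphic to $G$, nor to any subgroup of the plane Cremona group (Corollary \ref{cor: not cremona}). On the other hand, no element of $G$ is lost if Planck's constant is allowed to vary (Corollary \ref{cor: residual}).

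To compare relations we follow the line $x=t$ and the delta function at $x=t$, for a transcendental $t$, through a sequence of elementary transformations. Their singularities change by the same rules, except that residues of connections are defined only modulo the integers. We show that this discrepancy can always be absorbed by conjugates of $\tau$. We also need to know that elementary transformations generate both groups. This is a statement of Noether--Castelnuovo type, and we include a proof.

Non-commutative versions of particular birational transformations were constructed in \cite{PV}. The closest earlier work known to us is that of E.~Rains (\cite{Rai}). There, singularities of differential equations are encoded by blow-ups along an anticanonical curve, and integral transforms appear as changes of ruling on a non-commutative surface. The local data of Section \ref{section: local data} are an elementary form of this dictionary. The reduction of rank in Section \ref{section: reduction} is an adaptation of the algorithm of N.~Katz (\cite{Kat96}), as extended to irregular connections by P.~Deligne and D.~Arinkin (\cite{Ari}). We use the stationary phase formula and the invariance of the index of rigidity due to S.~Bloch and H.~Esnault (\cite{BE}). Both are stated in \ref{subsection: modules}.

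The ground field $k$ is an arbitrary algebraically closed field of characteristic zero.

Section \ref{section: elementary} introduces the two groups and their elementary transformations. In Section \ref{section: local data} we attach local data to plane curves and to modules over the Weyl algebra and show that the two kinds of data transform in the same way. Section \ref{section: pencils} treats the pencil associated to an automorphism, and Section \ref{section: reduction} uses it to obtain generators. The homomorphism $Q$ is constructed, and its kernel determined, in Section \ref{section: quantization}, which ends with a conjecture for several variables.

\section{Elementary transformations}\label{section: elementary}

\subsection{The two groups}
Let $A=k\langle x,y\rangle/(yx-xy-1)$ and let $D$ be its skew field of fractions. For a field $K\supseteq k$ we write $A_K=A\otimes_kK$ and $D_K=D\otimes_kK$. Let $G$ be the group of $k$-automorphisms of the commutative field $k(x,y)$ which preserve $\omega=dy\wedge dx$.

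For $r\in k(x)$ and a M\"obius transformation $\gamma\in k(x)$, each of the formulas
\begin{equation}\label{letters}
\begin{aligned}
T_r&\colon\ x\mapsto x, && y\mapsto y+r(x),\\
S_\gamma&\colon\ x\mapsto\gamma(x), && y\mapsto\gamma'(x)^{-1}y,\\
F&\colon\ x\mapsto y, && y\mapsto -x
\end{aligned}
\end{equation}
defines both an element of $G$ and an automorphism of $D$. We call these transformations \emph{elementary}. The twist $T_r$ is \emph{logarithmic} if $r=g'/g$ with $g\in k(x)^\times$. Equivalently, $r\,dx$ has only simple poles on $\PP^1$, with integer residues. A logarithmic twist is a product of conjugates of $\tau^{\pm1}$, where $\tau=T_{1/x}$.

\begin{lemma}\label{lemma: centralizer}
The centralizer of $x$ in $D$ is $k(x)$. An element of $G$ or of $\Aut(D)$ which fixes $x$ is a twist. A twist of $D$ is inner if and only if it is logarithmic.
\end{lemma}
\begin{proof}
Embed $D$ in the skew field $k(x)((y^{-1}))$ of formal pseudo-differential operators. There $[\sum a_jy^j,x]=\sum ja_jy^{j-1}$, which gives the first claim. If $\phi$ fixes $x$, then $\phi(y)-y$ commutes (respectively, Poisson commutes) with $x$, hence lies in $k(x)$. An element which implements $T_r$ commutes with $x$, and $g^{-1}yg=y+g'/g$ for $g\in k(x)^\times$.
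\end{proof}

\subsection{Words}
A \emph{word} is a finite sequence of the symbols \eqref{letters}. By composition, a word $W$ determines elements $\cl(W)\in G$ and $\qu(W)\in\Aut(D)$. In both groups the inverses of $T_r$, $S_\gamma$ and $F$ are $T_{-r}$, $S_{\gamma^{-1}}$ and $F^3$. Hence every word $W$ has an inverse word $W^{-1}$ which serves for both.

If $\phi$ is an automorphism of a ring and $N$ is a module, $N^\phi$ denotes $N$ with $a$ acting as $\phi(a)$. If $\phi\in G$ and $C$ is a plane curve at whose generic point the rational map $(\phi(x),\phi(y))$ is defined, $C^\phi$ denotes the closure of the image of $C$. Both actions are on the right.

\section{Local data}\label{section: local data}
In this section $\Omega$ is an algebraically closed field containing $k$, and points of $\Af^1\subset\PP^1$ are $\Omega$-points. The local coordinate at $p$ is $z=x-p$ if $p\in\Af^1$ and $z=1/x$ if $p=\infty$.

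\subsection{Directions}\label{subsection: directions}
A \emph{polar part} at $p$ is a finite sum $f=\sum c_\sigma z^{-\sigma}$ with $\sigma\in\mathbb{Q}_{>0}$ and $c_\sigma\in\Omega$. Its degree is the largest $\sigma$ which occurs, and $\deg0=0$. A \emph{direction} at $p$ is an orbit $d=[f]$ of polar parts under the Galois group of $\Omega((z))$. Its cardinality $e=e(d)$ is the least $e$ such that $f$ is a polynomial in $z^{-1/e}$. We put $u=z^{1/e}$ and $\deg d=\deg f$. A point is \emph{constant} if it lies in $\PP^1(k)$. A direction is \emph{constant} if $p$ is constant and the coefficients of $f$ lie in $k$.

For $p\in\Af^1$ let $\ver_p$ be the direction $[0]$ at $p$. For $a\in\Omega$ let $\hor_a$ be the direction $[ax]$ at $\infty$. We call these directions \emph{vertical} and \emph{horizontal} respectively.

The \emph{Legendre transform} $d\mapsto\hat d$ sends $\ver_p$ to $\hor_{-p}$ and $\hor_a$ to $\ver_a$. For any other direction, $y=df/dx$ is a non-constant element of $\Omega((u))$. Let $\hat p\in\PP^1$ be its value at $u=0$. Then $\hat d$ is the direction at $\hat p$ of the polar part of $f-xy$, regarded as a Puiseux series in $y-\hat p$ or $1/y$. In all cases (see \cite{Sab}, Section 3)
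\begin{equation}\label{legendre}
\begin{array}{lll}
\hat p=\infty, & e(\hat d)=e(d)(1+\deg f) & \text{if $p\neq\infty$,}\\
\hat p=\infty, & e(\hat d)=e(d)(\deg f-1) & \text{if $p=\infty$ and $\deg f>1$,}\\
\hat p=a, & e(\hat d)=e(d)(1-\deg f_1) & \text{if $p=\infty$, $f=ax+f_1$ and $\deg f_1<1$.}
\end{array}
\end{equation}
The square of the Legendre transform is induced by $x\mapsto-x$. In particular, the transform is bijective, and $\hat d$ is constant if and only if $d$ is.

\subsection{Data}
A partition $\lambda$ is a finite multiset of positive integers $\lambda_1\geq\lambda_2\geq\cdots$, continued by zeros. We write $|\lambda|=\sum\lambda_i$ and $\lambda\cdot\lambda'=\sum\lambda_i\lambda'_i$. Let $\Lambda$ be either $\Omega$ or $\Omega/\ZZ$. We refer to its elements as \emph{residues}, and call a residue constant if it comes from $k$.

\begin{definition}
A \emph{datum} $\mu$ of rank $n\geq1$ assigns a partition $\mu(d,\alpha)$ to each direction $d$ and each $\alpha\in\Lambda$. With the notation $|\mu(d)|=\sum_\alpha|\mu(d,\alpha)|$, we require that
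\begin{equation}\label{sum rule}
\sum_{d\text{ at }p}e(d)\,|\mu(d)|=n\qquad\text{for all $p\in\PP^1$,}
\end{equation}
and that $\mu$ be \emph{trivial} at all but finitely many $p\in\Af^1$, meaning $\mu(\ver_p,0)=(n)$.
\end{definition}

The pair $(d,\alpha)$ \emph{occurs} in $\mu$ if $\mu(d,\alpha)$ is non-empty. The \emph{polar parts of $\mu$ at $p$} form the list $f_1,\dots,f_n$ in which each element of each direction $d$ at $p$ is repeated $|\mu(d)|$ times.

The \emph{reduced datum} $\mu^\circ$ is obtained by deleting the largest part of $\mu(\ver_p,0)$ for every $p\in\Af^1$. By \eqref{sum rule} at $\infty$ it determines $n$, and the part deleted at $p$ is
\begin{equation}\label{deleted part}
n-\sum_{d\text{ at }p}e(d)\,|\mu^\circ(d)| .
\end{equation}
We also allow a datum \emph{of rank zero supported at $p\in\Af^1$}. By convention, the only non-empty partition of its reduced datum is $\mu^\circ(\ver_p,0)=(1)$.

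Suppose that $\mu$ and $\nu$ have positive ranks $n$ and $n'$, and polar parts $f_i$ and $g_j$ at $p$. Put
\[
\delta_p(\mu,\nu)=\sum_{i,j}\bigl(1+\deg(f_i-g_j)\bigr)-\sum_{d\text{ at }p}\sum_\alpha\mu(d,\alpha)\cdot\nu(d,\alpha),
\qquad
\chi(\mu,\nu)=2nn'-\sum_{p\in\PP^1}\delta_p(\mu,\nu).
\]
When $\nu$ is the datum of rank one with all polar parts and residues equal to zero we write $\delta_p(\mu)$ and $\chi(\mu)$. Note that
\begin{equation}\label{delta finite}
\delta_p(\mu)=\sum_{d\text{ at }p}e(d)(1+\deg d)\,|\mu^\circ(d)|\qquad\text{for $p\in\Af^1$.}
\end{equation}

\subsection{The datum of a curve}\label{subsection: curves}
Let $C\subset\Af^2_\Omega$ be an irreducible curve. Its \emph{rank} $n$ is the degree of $x$ on $C$. To the line $x=p$ we assign the datum of rank zero supported at $p$. Suppose that $n\geq1$.

The \emph{chart} of a direction $d=[f]$ is the plane with coordinates $(u,w)$. Away from the line $\ell=\{u=0\}$ it maps to $\Af^2$ by
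\begin{equation}\label{chart}
z=u^{e(d)},\qquad y\,dx=df+w\,\frac{du}{u},
\end{equation}
so that $\omega=dw\wedge du/u$. Let $C_d$ be the closure of the preimage of $C$. For $\alpha\in\Omega$ blow up the point $(0,\alpha)$, then the point where the exceptional curve meets the strict transform of $\ell$, and so on. Let $\mu_C(d,\alpha)$ be the partition formed by the multiplicities of the strict transforms of $C_d$ at these points.

The number $|\mu_C(d,\alpha)|$ is the intersection multiplicity of $C_d$ and $\ell$ at $(0,\alpha)$. It counts those among the $n$ Puiseux expansions of $y$ at $p$ for which $y\,dx=df+(\alpha+o(1))\,du/u$. Thus $\mu_C$ is a datum of rank $n$ with $\Lambda=\Omega$. In the chart of $\ver_p$ we have $y=w/u$. Therefore the points of the first exceptional curve over $(0,0)$, other than the one on the strict transform of $\ell$, are the points of the line $x=p$ in $\Af^2$.

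\begin{lemma}\label{lemma: bezout}
Let $C\neq C'$ be irreducible curves of positive rank. Then $\chi(\mu_C,\mu_{C'})\leq0$. Equality holds if, throughout the above blow-ups, the strict transforms of $C_d$ and $C'_d$ never meet at a point of an exceptional curve away from the strict transform of $\ell$.
\end{lemma}
\begin{proof}
Let $\lambda_i$ and $\lambda'_j$ be the branches of $y\,dx$ on $C$ and $C'$. The product $\prod_{i,j}(\lambda_i-\lambda'_j)$ is a non-zero rational section of the $nn'$-th power of the canonical bundle of $\PP^1$. Its orders therefore add up to $-2nn'$.

Fix $p$ and measure orders in $z$. If $f_i\neq g_j$, the factor $\lambda_i-\lambda'_j$ has order $-1-\deg(f_i-g_j)$. If $f_i=g_j=f\in d$, it has order $-1+\ord_u(w_i-w'_j)/e(d)$. For a fixed $f$, the sum of the numbers $\ord_u(w_i-w'_j)$ is the sum over $\alpha$ of the intersection multiplicities $I(d,\alpha)$ of $C_d$ and $C'_d$ at $(0,\alpha)$. Since $d$ has $e(d)$ elements, the order of the product at $p$ is
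\[
-\sum_{i,j}\bigl(1+\deg(f_i-g_j)\bigr)+\sum_{d\text{ at }p}\sum_\alpha I(d,\alpha).
\]
By Noether's formula $I(d,\alpha)\geq\mu_C(d,\alpha)\cdot\mu_{C'}(d,\alpha)$, with equality under the stated condition.
\end{proof}

\subsection{The datum of a module}\label{subsection: modules}
The results quoted below are often stated over $\mathbb{C}$. They hold over $\Omega$ because the objects involved are defined over countable subfields.

Let $M$ be a simple $A_\Omega$-module. Its \emph{rank} $n$ is the dimension of the generic fibre $\Omega(x)\otimes_{\Omega[x]}M$, which we view as a connection with $y=\nabla_{d/dx}$. If $n=0$, then $M\cong A_\Omega/A_\Omega(x-p)$, and we assign to it the datum of rank zero supported at $p$. Otherwise the generic fibre is irreducible and $M$ is its intermediate extension.

By the Levelt--Turrittin theorem, the formal connection $\Psi_p(M)=\Omega((z))\otimes_{\Omega[x]}M$ is a direct sum indexed by the directions $d=[f]$ at $p$. The summand of index $d$ is the direct image of $e^f\otimes R_d$, where $R_d$ is a regular connection over $\Omega((u))$, unique up to isomorphism. Here $e^f$ and $u^\beta$ denote the connections of rank one with connection forms $df$ and $\beta\,du/u$. The connection $R_d$ is a sum of blocks $u^\beta\otimes U$ with $\beta\in\Omega/\ZZ$ and $U$ unipotent and indecomposable. Define $\mu_M(d,\alpha)_i$ to be the number of blocks of rank at least $i$ with
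\begin{equation}\label{shift}
\beta+\frac{e(d)-1}{2}=\alpha .
\end{equation}
This is a datum of rank $n$ with $\Lambda=\Omega/\ZZ$. We use the following three results.

\subsubsection{The Euler--Poincar\'e formula}\label{subsubsection: EP}
For this material see \cite{Kat90}, 2.9 and \cite{Mal}, Chapter IV. For a connection over a field of Laurent series, $H^0$ and $H^1$ have the same finite dimension, and the residue pairing identifies $H^1$ with the dual of $H^0$ of the dual connection. For a connection of rank $N$ on $\Af^1$ without singular points, $\dim H^0-\dim H^1$ is $N$ minus the irregularity at $\infty$.

For simple modules $M$ and $N$ of positive rank, $\sum_{i,j}\deg(f_i-g_j)$ is the irregularity of $\Psi_p(M)^\vee\otimes\Psi_p(N)$, and $\sum_{d,\alpha}\mu_M(d,\alpha)\cdot\mu_N(d,\alpha)$ is the dimension of its $H^0$. The number $\chi(\mu_M,\mu_N)$ is the Euler characteristic of the intermediate extension to $\PP^1$ of the generic fibre of $M^\vee\otimes N$. In particular, $\chi(\mu_M)\leq0$ unless the generic fibre of $M$ is trivial.

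\subsubsection{Invariance of the index of rigidity}\label{subsubsection: BE}
According to Theorem 4.3 of \cite{BE}, if a holonomic module and its Fourier transform are both intermediate extensions of their generic fibres, then they have the same index of rigidity. This index is the Euler characteristic just described, formed with two copies of the same module. Suppose that $M$ and $N$ are simple and that $M$, $N$, $M^F$, $N^F$ have positive rank. Applying the theorem to $M$, $N$ and $M\oplus N$ we obtain
\[
\chi(\mu_{M^F},\mu_{N^F})=\chi(\mu_M,\mu_N).
\]

\subsubsection{The stationary phase formula}\label{subsubsection: stationary phase}
For a holonomic module $M$ let $R^\circ_d(M)=R_d$ if $d$ is not vertical. For $d=\ver_p$ let $R^\circ_d(M)$ be the regular connection whose monodromy is that of the moderate vanishing cycles of $M$ at $p$. The formula says that the blocks of $R^\circ_{\hat d}(M^F)$ are those of $R^\circ_d(M)$, with $\beta$ replaced by $\beta+(e(d)+e(\hat d))/2$ modulo $\ZZ$. See \cite{Mal}, \cite{BE}, \cite{GL} and, for this explicit form, \cite{Sab}, Sections 3 and 5, and \cite{Fan}. In \cite{Sab} the shift is written as half of a pole order, which is congruent to $e(d)+e(\hat d)$ modulo two.

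\subsection{Transformation rules}
The automorphisms $T_r$ and $S_\gamma$ preserve $\Omega(x)[y]$, hence act on generic fibres. We let them act on simple modules of positive rank accordingly.

\begin{prop}\label{prop: rules}
Let $X$ be an irreducible curve or a simple module. In (1) and (2) assume that it has positive rank.
\begin{enumerate}
\item[(1)] Write $r\,dx=dg+c\,dz/z+(\text{regular})$ at $p$, where $g$ is a polar part. Then, for $d=[f]$ at $p$,
\[
\mu_{X^{T_r}}([f+g],\alpha+e(d)c)=\mu_X(d,\alpha).
\]
\item[(2)] $\mu_{X^{S_\gamma}}(\gamma d,\alpha)=\mu_X(d,\alpha)$, where $\gamma d$ is the direction at $\gamma(p)$ of the polar part of $f\circ\gamma^{-1}$.
\item[(3)] $\mu^\circ_{X^F}(\hat d,\alpha)=\mu^\circ_X(d,\alpha)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X$ be a module. Then (1) and (2) follow from the definition. For an intermediate extension, passing to vanishing cycles shortens each block with $\beta=0$ by one, which deletes the largest part of $\mu_X(\ver_p,0)$. For $A_\Omega/A_\Omega(x-p)$ the vanishing cycles are trivial of rank one. Hence $R^\circ_d$ is described by $\mu^\circ_X$, and (3) follows from \ref{subsubsection: stationary phase} and \eqref{shift}.

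Let $X$ be a curve. The partitions are unaffected by a formal change of coordinates of the form
\begin{equation}\label{admissible change}
(u,w)\mapsto(u\cdot\text{unit},\ w+O(u))
\end{equation}
in $\Omega[w][[u]]$. In (1) and (2) the relevant charts differ by such a change.

For (3) put $\hat x=y$ and $\hat y=-x$, and let $(\hat u,\hat w)$ be the coordinates on the chart of $\hat d$. If $d=\hor_a$, then $y=a-uw$ and $(\hat u,\hat w)=(-uw,w)$. If $d=\ver_p$, then $(u,w)=(\hat u\hat w,\hat w)$. In either case the horizontal chart is the affine piece of the blow-up of the vertical chart at the origin which contains the strict transform of $\ell$. This proves (3) for these directions. The lines $x=p$ and $y=a$ are covered by our convention in rank zero.

Suppose that $d=[f]$ is neither vertical nor horizontal. In the third case of \eqref{legendre} write $f=ax+f_1$ as there. In the other two put $a=0$ and $f_1=f$. Let $q\geq1$ be the order of the pole of $f_1$ in $u$, and let $y_0=df/dx$. In the chart of $d$,
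\[
y-a=(y_0-a)\Bigl(1+\frac{w}{u\,df_1/du}\Bigr)=(y_0-a)\bigl(1+O(u^q)\bigr).
\]
By \eqref{legendre}, $y_0-a$ has order $\pm e(\hat d)$. Hence $\hat u=u\cdot\text{unit}$, and $y(u,w)=y_0(u_0)$ for some $u_0=u(1+O(u^q))$.

Write $x=b+u^{\pm e(d)}$, where $b=p$ or $b=0$. Then
\[
f-xy=f_1(u)-u^{\pm e(d)}(y-a)-by .
\]
The first two terms on the right have poles of order $q$. Replacing $u$ by $u_0$ while keeping $y$ fixed therefore changes this expression by an element of $\Omega[w][[u]]$. After the replacement its polar part is $\hat f(\hat u)$, by the definition of $\hat d=[\hat f]$. So $h=f-xy-\hat f(\hat u)$ lies in $\Omega[w][[u]]$. Differentiating at fixed $w$ and using $\hat y\,d\hat x=y\,dx-d(xy)$, we get
\[
\hat w\,\frac{d\hat u}{\hat u}=w\,\frac{du}{u}+dh .
\]
Thus $\hat w=w+O(u)$, and the two charts differ by a change of the form \eqref{admissible change}.
\end{proof}

Write $a^+=\max(a,0)$. Combining part (3) with \eqref{legendre}, \eqref{sum rule} and \eqref{delta finite} gives the following.

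\begin{cor}\label{cor: fourier rank}
If $X$ has positive rank and polar parts $f_j$ at $\infty$, then
\[
\rk X^F=\sum_{p\in\Af^1}\delta_p(\mu_X)+\sum_j(\deg f_j-1)^+ .
\]
\end{cor}

\section{Pencils}\label{section: pencils}
From now on $K=k(t)$ and $\Omega$ is an algebraic closure of $K$. Given $\phi$ in $G$ or in $\Aut(D)$ we put $\xi=\phi^{-1}(x)$ and $\eta=\phi^{-1}(y)$.

\subsection{Classical and quantum pencils}
Let $L$ be the line $x=t$. A \emph{classical pencil} is a curve $L^\phi$ with $\phi\in G$. This is the curve $\xi=t$. Its function field is $K(\eta)$, so it is irreducible over $\Omega$ and has a datum.

Let $P=D_K/D_K(x-t)$. A \emph{quantum pencil} is a $D_K$-module $P^\phi$ with $\phi\in\Aut(D)$. Up to isomorphism it depends only on the class of $\phi$ in $\Out(D)$. We identify $P^\phi\cong D_K/D_K(\xi-t)$ with $D$, on which $t$ acts as right multiplication by $\xi$.

\begin{lemma}\label{lemma: socle}
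The module $P^\phi=D$ has a unique simple $A_K$-submodule $M$. It satisfies $M\eta\subseteq M$ and $\End_{A_K}(M)=K$.
\end{lemma}
\begin{proof}
If $a\xi=b$ with non-zero $a,b\in A$, then $ta-b$ kills $1\in D$. So $A_K\cdot1$ has finite length and contains a simple submodule $M$. It is unique because any two non-zero left $A$-submodules of $D$ intersect. The map $M\to D/M$, $m\mapsto m\eta$, is $A_K$-linear. It vanishes, since $M$ is simple and torsion-free over $A$ whereas $D/M$ is torsion. Finally $D\otimes_AM=D$, so an endomorphism of $M$ is right multiplication by an element commuting with $\xi$. By Lemma \ref{lemma: centralizer} this element lies in $k(\xi)$.
\end{proof}

It follows that $M\otimes_K\Omega$ is simple. Its rank and datum will be called the rank and datum of the pencil. Proposition \ref{prop: rules} applies to quantum pencils. For $F$ this is clear, as $F$ preserves $A$. The automorphisms $T_r$ and $S_\gamma$ preserve $A'=k(x)[y]$, and the generic fibre of $M$ is that of $A'M$, which is the unique simple $A'\otimes_kK$-submodule of the pencil.

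\begin{lemma}\label{lemma: rank zero}
A pencil of rank zero is supported at $\gamma(t)$ for some M\"obius transformation $\gamma$. It is unchanged by $T_r$, and $S_\beta$ moves its support to $\beta(\gamma(t))$. If the pencil of $\phi$ is supported at $t$, then $\phi$ is a twist, up to an inner automorphism in the quantum case.
\end{lemma}
\begin{proof}
The support is Galois invariant, hence equals $\gamma(t)$ for a rational function $\gamma$. In the classical case $x=\gamma(\xi)$. Since $k(x)$ is algebraically closed in $k(x,y)$, we get $\xi\in k(x)$, and $\gamma$ has degree one. In the quantum case $xb=b\gamma(\xi)$ for some non-zero $b\in M$. Then $x=\gamma(b\xi b^{-1})$, and $b\xi b^{-1}\in k(x)$ by Lemma \ref{lemma: centralizer}. Again $\gamma$ has degree one. So the pencil is the line $x=\gamma(t)$ or the module $D_K/D_K(x-\gamma(t))$, which gives the second claim. If $\gamma(t)=t$, then $\xi$ is equal (respectively, conjugate) to $x$, and Lemma \ref{lemma: centralizer} applies.
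\end{proof}

\subsection{Numerical properties}
Let $\widetilde\Omega$ be an algebraic closure of the field of fractions of the domain $\Omega\otimes_k\Omega$. It contains two copies of $\Omega$, which intersect in $k$. We write $t$ and $s$ for the two images of $t$. Extending scalars along the two embeddings turns a pencil $X$ into objects $X_t$ and $X_s$ over $\widetilde\Omega$.

\begin{prop}\label{prop: numerical}
Let $X$ be a classical or quantum pencil of positive rank with datum $\mu$. Identify $\mu$ with the datum of $X_t$, and let $\nu$ be the datum of $X_s$.
\begin{enumerate}
\item[(1)] If $(d,\alpha)$ occurs in $\mu$ and $d$ is constant, then $\alpha$ is constant.
\item[(2)] $|\mu^\circ(d)|\neq0$ for some non-constant direction $d$.
\item[(3)] $\chi(\mu,\nu)\geq0$.
\item[(4)] $\chi(\mu)\leq0$.
\end{enumerate}
\end{prop}

By (2), $X$ is neither the line $y=0$ nor a module with trivial generic fibre. So (4) follows from Lemma \ref{lemma: bezout} and \ref{subsubsection: EP}. The other parts are proved in the next two subsections.

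\subsection{The classical case}
Call a divisorial valuation of $k(x,y)$ \emph{transversal} if it is trivial on $k(\xi)$. Since $\omega=d\eta\wedge d\xi$, the order of $\omega$ is $-2$ at the transversal valuation $\eta=\infty$ and $0$ at all the others.

Let $d=[f]$ be a constant direction. Its chart is defined over $k$, and $k(u,w)$ is a cyclic extension of $k(x,y)$. A non-trivial element $u\mapsto\zeta u$ of the Galois group adds to $w$ the non-zero polar part $u\frac{d}{du}(f(u)-f(\zeta u))$. So it does not fix any valuation $v$ with $v(u)>0$ and $v(w)\geq0$. Hence a divisorial valuation centred on $\ell$ is unramified over $k(x,y)$, and the order of $\omega$ may be computed in the chart. This order is $-1$ for $\ell$ itself and is always at least $-1$. After any number of the blow-ups of \ref{subsection: curves}, $\omega$ is regular away from the strict transform of $\ell$. The order is therefore positive for a divisor lying over a point of an exceptional curve away from that strict transform. We conclude:
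\begin{itemize}
\item[(a)] $\xi$ is constant on $\ell$;
\item[(b)] no extension of the valuation $\eta=\infty$ is centred on $\ell$;
\item[(c)] for $\alpha\in k$, the function $\xi$ has no point of indeterminacy on an exceptional curve over $(0,\alpha)$ away from the strict transform of $\ell$.
\end{itemize}
For (c), recall that over a point of indeterminacy there is a divisor on which $\xi$ is non-constant.

If $(d,\alpha)$ occurs with $\alpha\notin k$, then $\xi$ takes the value $t$ at a point lying over the generic point of $\ell$. This contradicts (a), and (1) follows.

The place $\eta=\infty$ is a branch of $X$. Its direction $d$ is non-constant by (b). If $|\mu^\circ(d)|=0$, then $d$ is vertical and $y$ is finite on the branch. The valuation is then centred on $\Af^2$, where $\omega$ is regular, which is absurd. This proves (2).

For (3) we check the condition for equality in Lemma \ref{lemma: bezout}. Suppose that $(d,\alpha)$, at the point $p$, occurs in both $\mu$ and $\nu$. If $p$ is constant, then $d$ and $\alpha$ are defined over both copies of $\Omega$, hence constant. A common point of the strict transforms is a point of indeterminacy of $\xi$, and (c) applies. If $p$ is not constant, then one of $\mu$, $\nu$ is trivial at $p$. A point violating the condition would be a common point of $X_t$ and $X_s$ in $\Af^2$ with $x=p$. But such common points are points of indeterminacy of $\xi$, and are defined over $k$. \qed

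\subsection{The quantum case}
Let $B=k(\xi)[\eta]\subset D$. It is a simple ring with skew field of fractions $D$. We embed $D$ in $k(\xi)((\eta^{-1}))$. Let $\ord$ be the order in $\eta$, and let $\res\colon D\to k(\xi)\cong K$ be the coefficient of $\eta^{-1}$, that is, the residue of \cite{Adl}. The map $\res$ is $k(\xi)$-linear on both sides.

\subsubsection{Choice of coordinates}
By Proposition \ref{prop: rules} and \ref{subsubsection: BE}, we may replace $X$ by $X^{T_{cx}F}$ for any $c\in k$ for which the latter has positive rank. This amounts to replacing the generators $x$, $y$ of $A$ by $y+cx$, $-x$.

Since $[y,x]=1$, we have $\ord x+\ord y\geq1$. Hence $\ord(y+cx)>0$ for all but at most one $c$. A generator of $M$ is killed by a non-zero element of $A_K$. For almost all $c$ this element is, up to a scalar, monic in the second of the new generators. We may therefore assume that $\ord x>0$ and that $M$ is finitely generated over $K[x]$. Since $M$ carries a connection, it is free of some rank $n\geq1$. The datum is now trivial on $\Af^1$. Put $z=1/x$ and $\Psi=\Omega((z))\otimes_{K[x]}M$.

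\subsubsection{Constant directions}
The operator $\partial m=-m\eta$ on $M$ commutes with $A$ and satisfies the Leibniz rule with respect to $d/dt$. Let $d=[f]$ be constant. Then $\partial$ extends to $\Omega((u))\otimes M$ and commutes with $\theta=\nabla_{u\,d/du}-u\,df/du$.

Let $\beta\in\Omega$ be an eigenvalue of $\theta$. Its generalized eigenspace is finite dimensional, so we may choose $m$ with $(\theta-\beta)^Nm=0\neq(\theta-\beta)^{N-1}m$ and $N$ maximal. Applying $\partial$ gives
\[
(\theta-\beta)^N\partial m=N\frac{d\beta}{dt}\,(\theta-\beta)^{N-1}m .
\]
By the maximality of $N$ we get $d\beta/dt=0$. This proves (1). Consequently
\begin{equation}\label{splitting}
\Psi\cong\bigl(\Omega((z))\otimes_{k((z))}V\bigr)\oplus\Psi',
\end{equation}
where $V$ is a connection over $k((z))$ and all directions of $\Psi'$ are non-constant.

\subsubsection{The bimodule $H$}
Let $M'=\Ext^1_{A_K}(M,A_K)$. It is the dual connection $\Hom_{K[x]}(M,K[x])$, regarded as a right module, and it is simple. Moreover $M'\otimes_AD\cong D_K/(\xi-t)D_K$, which is $D$ with $t$ acting as left multiplication by $\xi$. So $M'$ is identified with the simple submodule given by the right-handed version of Lemma \ref{lemma: socle}. In particular $M'\subset D$ and $\eta M'\subseteq M'$.

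Since $A$ is hereditary and $M\subset D$, the module $M$ is flat over $A$. Hence multiplication identifies $H=M'\otimes_AM$ with $M'M\subset D$. This is a non-zero $B$-sub-bimodule of $D$. It meets $B$ in a non-zero ideal, so $B\subseteq H$. We regard $D$ as a module over the principal ideal domain $R=k(t)\otimes_kk(s)$, with $t$ and $s$ acting as left and right multiplication by $\xi$.

Let $E=M'\otimes_{k[x]}M$. This is the free $R[x]$-module $\Hom_{R[x]}(M_t,M_s)$ of rank $n^2$, where $M_t$ and $M_s$ are the two extensions of scalars of $M$ to $R$. It carries the connection
\[
\nabla(m'\otimes m)=m'\otimes ym-m'y\otimes m .
\]
The cokernel of $\nabla$ is $H$ and its kernel is $\Tor_1^A(M',M)=0$. The reduction $E/(t-s)E$ is $\End_{K[x]}(M)$, with $H^0=K$ and $H^1=H/(t-s)H$. Let $f_i$ and $g_j$ be the polar parts of $\mu$ and $\nu$ at $\infty$, numbered correspondingly. By \ref{subsubsection: EP},
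\begin{equation}\label{two indices}
\rk_RH=\sum_{i,j}\deg(f_i-g_j)-n^2,\qquad
\dim_KH/(t-s)H=\sum_{i,j}\deg(f_i-f_j)-n^2+1 .
\end{equation}

\begin{lemma}\label{lemma: one moving}
The connection $\Psi'$ in \eqref{splitting} is irreducible and, in particular, non-zero.
\end{lemma}
\begin{proof}
Right multiplication by $-\eta$ is a connection on the $R$-module $D$ along $d/ds$. A finitely generated $R$-module with such a connection is torsion-free. For $h\in D$ choose non-zero $a,b\in B$ with $ah,hb\in B$. Then $(BhB+B)/B$ is a quotient of $(B/Ba)\otimes_k(B/bB)$, hence is finitely generated over $R$. Thus $H/B$ is a directed union of finitely generated submodules with connection. The quotient of any one of these by a smaller one is torsion-free, and $H$ has finite rank. So the union stabilizes, and $H/B$ is free of finite rank.

On $B$ the operator $t-s=[\xi,\,\cdot\,]$ is surjective and locally nilpotent. It follows that the two numbers in \eqref{two indices} are equal, that is,
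\[
\sum_{i,j}\bigl(\deg(f_i-g_j)-\deg(f_i-f_j)\bigr)=1 .
\]
Every term is non-negative, as $f_i-f_j$ is a specialization of $f_i-g_j$. The terms with $i$ and $j$ in one composition factor of $\Psi$ add up to a difference of two irregularities, which is an integer. This integer is positive if the direction of the factor is non-constant, because of the terms with $i=j$. If all directions were constant the whole sum would vanish. Hence there is exactly one composition factor with non-constant direction.
\end{proof}

The lemma proves (2).

\subsubsection{Restriction to infinity}
Let $H_\infty$ be the cokernel of $\nabla$ on $k(t,s)((z))\otimes_{R[x]}E$. By \ref{subsubsection: EP} and \eqref{two indices},
\[
\chi(\mu,\nu)=\dim H_\infty-\rk_RH .
\]
Since $B$ is a torsion $R$-module, (3) is a consequence of the following lemma.

\begin{lemma}
The kernel $Y$ of the map $H\to H_\infty$ is contained in $B$.
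\end{lemma}
\begin{proof}
The connection along $d/ds$ acts compatibly on $H$ and $H_\infty$, so $Y\eta\subseteq Y$. An element $h\in D$ with $\res(h\eta^j)=0$ for all $j\geq0$ lies in $B$. It therefore suffices to show that $\res$ vanishes on $Y$.

Represent $h\in Y$ by $\varepsilon\in E$, and let $\varepsilon_0\in\End_{K[x]}(M)$ be the reduction of $\varepsilon$ modulo $t-s$. We claim that $\varepsilon_0$ lies in the image of $\nabla$ on $K((z))\otimes\End_{K[x]}(M)$. By the duality in \ref{subsubsection: EP} we must check that $\Res_\infty\tr(g\varepsilon_0)\,dx=0$ for every horizontal endomorphism $g$ of $\Psi$. By Lemma \ref{lemma: one moving}, these endomorphisms are spanned over $\Omega$ by the identity and the horizontal endomorphisms of $V$. For the identity the residue vanishes because $\tr\varepsilon_0$ is a polynomial.

Let $g$ be a horizontal endomorphism of $V$. Compose the projection of $\Psi_s$ onto the first summand in \eqref{splitting}, the map $g$, and the inclusion of the first summand into $\Psi_t$. We obtain a horizontal map $\tilde g\colon\Psi_s\to\Psi_t$ with matrix entries in $(\Omega\otimes_k\Omega)((z))$. As $h\in Y$, the element $\Res_\infty\tr(\tilde g\varepsilon)\,dx$ of the domain $\Omega\otimes_k\Omega$ is zero. Its image under the multiplication map $\Omega\otimes_k\Omega\to\Omega$ is $\Res_\infty\tr(g\varepsilon_0)\,dx$. The claim follows.

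Define a functional $\rho$ on $K((z))\otimes\End_{K[x]}(M)$ by
\[
\rho\Bigl(\sum_jc_jz^j\otimes m'\otimes m\Bigr)=\sum_jc_j\res(m'z^jm).
\]
The sum is finite because $\ord z<0$, and $\rho$ is well defined because $\res$ is linear on both sides. It kills the image of $\nabla$, since $dz^j/dx+z^jy-yz^j=0$ in $D$. Hence $\res h=\rho(\varepsilon_0)=0$.
\end{proof}

The proof of Proposition \ref{prop: numerical} is complete.

\section{Reduction of rank}\label{section: reduction}
Here $X$ is a classical or quantum pencil of rank $n\geq1$, and $\mu$, $\nu$ are as in Proposition \ref{prop: numerical}. We follow the scheme of \cite{Ari}, with $\chi(\mu,\nu)$ in place of the index of rigidity. The point is to use only transformations defined over $k$.

\subsection{A local estimate}
Let $p$ be a constant point and let $g_1,\dots,g_n$ be the polar parts of $\nu$ at $p$. For a pair $(d,\alpha)$ at $p$ which occurs in $\mu$, with $d=[f]$, put
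\[
\kappa(d,\alpha)=\sum_j\bigl(1+\deg(f-g_j)\bigr)-\frac{\nu(d,\alpha)_1}{e(d)}\ \geq0 .
\]
These numbers are unchanged by twists and M\"obius transformations. Since $\lambda\cdot\lambda'\leq|\lambda|\lambda'_1$,
\begin{equation}\label{average}
\delta_p(\mu,\nu)\geq\sum_{d\text{ at }p}\sum_\alpha e(d)\,|\mu(d,\alpha)|\,\kappa(d,\alpha).
\end{equation}

Call $(d,\alpha)$ \emph{special} if $d$ is non-constant or $e(d)>1$. In this case write $f=f_0+f_1$, where $f_0$ is the longest initial segment of $f$, in order of decreasing degree, with integer exponents and coefficients in $k$. Put $\sigma=\deg f_1>0$ and $\sigma_j=\deg(g_j-f_0)$.

\begin{lemma}\label{lemma: special}
Suppose that $(d,\alpha)$ is special. If $\sigma\leq2$, then $\kappa(d,\alpha)\geq n+\sum_j(\sigma_j-1)^+$. If $\sigma>2$, then $\kappa(d,\alpha)\geq2n$. Both inequalities are strict when $d$ is non-constant.
\end{lemma}
\begin{proof}
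Let $e=e(d)$. Put $\epsilon_j=1$ if $g_j\in d$ and $\epsilon_j=0$ otherwise. If $d$ is non-constant, all $\epsilon_j$ vanish. The list of the $g_j$ is Galois invariant and $\sum\epsilon_j\geq e\,\nu(d,\alpha)_1$. Hence $\kappa(d,\alpha)\geq\sum_j\kappa_j$, where
\[
\kappa_j=1+\frac1e\sum_{\tilde f\in d}\deg(\tilde f-g_j)-\frac{\epsilon_j}{e^2}.
\]

Suppose that $\sigma_j\neq\sigma$ or that the leading coefficient of $f_1$ is not in $k$. Then $\kappa_j=1+\max(\sigma,\sigma_j)$. This exceeds $1+(\sigma_j-1)^+$, and it exceeds $2$ when $\sigma>2$.

Otherwise $\sigma_j=\sigma=a/b$ in lowest terms, where $b\geq2$ divides $e$. The leading coefficient of $\tilde f-f_0$ takes $b$ distinct values equally often. Therefore
\[
\kappa_j\geq1+\sigma\Bigl(1-\frac1b\Bigr)-\frac{\epsilon_j}{b^2}\geq1+\frac{ab-a-1}{b^2},
\]
and the last inequality is strict if $\epsilon_j=0$. We always have $ab-a-1\geq0$. If $\sigma<2$, then $a+1\leq2b\leq b^2$, so $ab-a-1\geq ab-b^2$. In this case the right hand side is at least $1+(\sigma-1)^+$. If $\sigma>2$, then $ab-a-1\geq(2b+1)(b-1)-1\geq b^2$, and the right hand side is at least $2$.
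\end{proof}

\subsection{Generators}

\begin{prop}\label{prop: reduction}
There is a word which carries $X$ to a pencil of rank less than $n$.
\end{prop}
\begin{proof}
At each constant point $p$ choose a pair occurring in $\mu$ for which $\kappa$ is least, and call this value $\kappa_p$. A non-constant point $p\in\Af^1(\Omega)$ has two images in $\Af^1(\widetilde\Omega)$, each of which contributes $n\delta_p(\mu)$ to the sum defining $\chi(\mu,\nu)$. So \eqref{average}, \eqref{sum rule} and Proposition \ref{prop: numerical}(3) give
\[
\sum_{p\text{ constant}}\kappa_p+2\sum_{p\text{ non-constant}}\delta_p(\mu)\leq2n .
\]
Put
\[
\Theta=\sum_{p\text{ constant}}\kappa_p+\sum_{p\text{ non-constant}}\delta_p(\mu)\leq2n .
\]
If $\Theta=2n$, then $\mu$ is trivial at the non-constant points, and at a constant point every occurring pair minimizes $\kappa$. By Proposition \ref{prop: numerical}(2) we may then choose a pair with non-constant direction at one of the points. Thus we may assume that either $\Theta<2n$ or some chosen direction is non-constant.

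A chosen pair which is not special has constant direction with $e(d)=1$, and has constant residue by Proposition \ref{prop: numerical}(1). A rational form $r\,dx$ over $k$ can have arbitrary principal parts at finitely many points of $\Af^1(k)$, and an arbitrary polynomial part. So a single twist turns all chosen pairs at points $p\in\Af^1(k)$ which are not special into $(\ver_p,0)$. After this $\kappa_p=\delta_p(\mu)$ at these points. The same twist can add any element of $xk[x]$ to the polar parts at $\infty$.

\emph{Case 1: some chosen pair is special.} By Lemma \ref{lemma: special} and our assumption, there is exactly one such pair and it has $\sigma\leq2$. Move it to $\infty$ by a M\"obius transformation. Then twist as above, arranging that $f_0=0$. Corollary \ref{cor: fourier rank} and Lemma \ref{lemma: special} give
\[
\rk X^F=\Theta-\kappa_\infty+\sum_j(\sigma_j-1)^+\leq\Theta-n\leq n .
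\]
By our assumption one of the two inequalities is strict.

\emph{Case 2: no chosen pair is special.} Then $\Theta<2n$. Twist as above, so that the chosen pair at $\infty$ becomes $(\hor_0,\alpha)$ with $\alpha$ constant. Let $f_j$ be the polar parts of $\mu$ at $\infty$. We have
\[
\Theta=\sum_{p\in\Af^1}\delta_p(\mu)+\sum_j(1+\deg f_j)-\mu(\hor_0,\alpha)_1 .
\]
If $\alpha=0$, then $\chi(\mu)=2n-\Theta>0$, contrary to Proposition \ref{prop: numerical}(4). So $\alpha\neq0$. We may suppose that $X^F$ has positive rank, as otherwise we are done. By \eqref{deleted part}, \eqref{legendre} and Corollary \ref{cor: fourier rank}, the part deleted from the datum of $X^F$ at $0$ is
\[
m=\rk X^F-\sum_j(1-\deg f_j)^+=\sum_{p\in\Af^1}\delta_p(\mu)+\sum_j(\deg f_j-1).
\]
Let $c\in k$ represent $\alpha$, and apply $T_{-c/x}$ to $X^F$. No direction changes, but the part deleted at $0$ is now $\mu(\hor_0,\alpha)_1$ instead of $m$. So the size of the reduced datum in the direction $\ver_0$ increases by $m-\mu(\hor_0,\alpha)_1$, and its size in every other direction stays the same. Now apply $F$ once more. Without the twist the resulting rank would be $n$. With it, by Proposition \ref{prop: rules}(3), the rank is
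\[
n+m-\mu(\hor_0,\alpha)_1=\Theta-n<n .\qedhere
\]
\end{proof}

\begin{cor}\label{cor: generators}
Every element of $G$ is of the form $\cl(W)$. Every automorphism of $D$ is of the form $\qu(W)$, up to an inner automorphism.
\end{cor}
\begin{proof}
By induction, some word carries the pencil of a given automorphism to a pencil of rank zero. Now apply Lemma \ref{lemma: rank zero}.
\end{proof}

\section{The quantization homomorphism}\label{section: quantization}
For a word $W$ we abbreviate $L^{\cl(W)}$ to $L^W$ and $P^{\qu(W)}$ to $P^W$.

\subsection{Matching pencils}

\begin{definition}
A classical pencil $C$ \emph{matches} a quantum pencil $X$ in either of two cases. The first is that both have rank zero and the same support. The second is that both have positive rank and, for all $d$ and $\alpha\in\Omega$,
\begin{equation}\label{matching}
\mu_X(d,\alpha+\ZZ)=\bigcup_{m\in\ZZ}\mu_C(d,\alpha+m),
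\end{equation}
where the union is that of multisets, with multiplicities added.

A classical pencil $C$ is \emph{aligned} if it has rank zero, or if $\mu_C(\ver_p,0)_1\geq\mu_C(\ver_p,m)_1$ for all $p\in\Af^1(\Omega)$ and $m\in\ZZ$.
\end{definition}

Clearly $L$ matches $P$.

\begin{lemma}\label{lemma: matching}
Suppose that $C$ matches $X$. Then $C^{T_r}$ matches $X^{T_r}$ and $C^{S_\gamma}$ matches $X^{S_\gamma}$. If $C$ is aligned, then $C^F$ matches $X^F$.
\end{lemma}
\begin{proof}
The first claim follows from Proposition \ref{prop: rules} and Lemma \ref{lemma: rank zero}. If $C$ is aligned, then at each point the parts deleted from $\mu_C$ and $\mu_X$ are equal. So \eqref{matching} holds for the reduced data. By Proposition \ref{prop: rules}(3) it holds for the reduced data of $C^F$ and $X^F$. In particular these two pencils have the same rank. If it is zero, they have the same support. If it is positive, their deleted parts agree by \eqref{deleted part}, and restoring them gives \eqref{matching}.
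\end{proof}

\subsection{Classical relations}\label{subsection: classical relations}
Let $\hbar$ be a non-zero element of an extension of $k$. For a word $W$ let $W_\hbar$ be the word obtained by the substitutions
\[
T_r\mapsto T_{r/\hbar},\qquad S_\gamma\mapsto S_\gamma,\qquad F\mapsto FS_{\hbar x}.
\]
Then $\cl(W_\hbar)$ is the conjugate of $\cl(W)$ by the dilation $(x,y)\mapsto(x,y/\hbar)$, and $L^{W_\hbar}$ is the image of $L^W$ under this dilation. By \eqref{chart}, the dilation divides all polar parts and residues by $\hbar$ and does not change the partitions.

\begin{prop}\label{prop: relations}
If $\cl(W)=1$, then $\qu(W)$ is inner.
\end{prop}
\begin{proof}
Let $\hbar$ be transcendental over $\Omega$, and take an algebraic closure $k'$ of $k(\hbar)$ as the ground field. For any word $U$ over $k$, the residues of $L^{U_\hbar}$ lie in $\hbar^{-1}\Omega$, which contains no non-zero integer. So $L^{U_\hbar}$ is aligned. By Lemma \ref{lemma: matching} and induction on the length of $U$, the pencil $L^{U_\hbar}$ matches $P^{U_\hbar}$.

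Take $U=W$. Since $L^{W_\hbar}=L$, Lemma \ref{lemma: rank zero} shows that $\qu(W_\hbar)$ agrees up to an inner automorphism with a twist $T_r$, $r\in k'(x)$. Next take $U=F$ and $U=FW$. These words give the same classical pencil, of rank one. Hence $P^{F_\hbar}$ and $(P^{F_\hbar})^{T_r}$ have the same datum. By Proposition \ref{prop: rules}(1), $r\,dx$ has only simple poles, with integer residues. Thus $\qu(W_\hbar)$ is inner.

It remains to specialize $\hbar$ to $1$. The conjugating element $b$ lies in the Weyl skew field over a finite extension $k_1$ of $k(\hbar)$. Choose a discrete valuation $v$ of $k_1$ over the place $\hbar=1$. Its residue field is $k$. Extend $v$ to $A_{k_1}$ by taking the least valuation of the coefficients. Since $A$ is a domain this is a valuation, and it extends to the skew field of fractions, with residue skew field $D$.

Each letter of $W_\hbar$ sends $x$ and $y$ into the valuation ring, and their residues are given by the same formulas with $\hbar=1$. Those formulas define an automorphism of $D$. Hence the letter sends elements of $A_{k_1}$ of valuation zero to elements of valuation zero. It therefore preserves $v$, and it induces that automorphism on $D$. Consequently $\qu(W_\hbar)$ induces $\qu(W)$. After multiplying $b$ by a scalar we have $v(b)=0$, and then $\qu(W)$ is conjugation by the residue of $b$.
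\end{proof}

\subsection{Quantum relations}

\begin{lemma}\label{lemma: size one}
Let $\mu$ be the datum of $L^W$ or of $P^W$. Then the sum of $|\mu^\circ(d)|$ over all non-constant directions $d$ is equal to one.
\end{lemma}
\begin{proof}
This is true for the empty word. The sum is preserved by $F$, by Proposition \ref{prop: rules}(3). The transformations $T_r$ and $S_\gamma$ permute the non-constant directions. A non-constant vertical direction lies at a non-constant point $p$. There $r\,dx$ is regular and $\gamma(p)\neq\infty$, so the deleted parts at such points correspond. Hence these transformations preserve the sum as well.
\end{proof}

\begin{prop}\label{prop: alignment}
Any word $W$ can be turned, by inserting logarithmic twists, into a word $W'$ such that $L^{W'}$ matches $P^{W'}$.
\end{prop}
\begin{proof}
We argue by induction on the length of $W$. By Lemma \ref{lemma: matching} it suffices to show the following: if $C=L^U$ matches $X=P^U$ and has rank $n\geq1$, then some logarithmic twist makes $C$ aligned.

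For $p\in\Af^1(k)$ choose $m_p\in\ZZ$ for which $\mu_C(\ver_p,m_p)_1$ is largest. Almost all $m_p$ are zero. After the twist by $r=-\sum m_p/(x-p)$ the condition of alignment holds at every constant point. The twist does not affect the datum at non-constant points.

We claim that the condition holds automatically at a non-constant point $p$. Suppose that $(\ver_p,m)$ occurs in $\mu_C$ for an integer $m\neq0$. By Lemma \ref{lemma: size one}, $\mu_C(\ver_p,m)=(1)$, and this is the only non-empty partition of $\mu_C^\circ$ with non-constant direction. Hence $\mu_C(\ver_p,0)_1=n-1$, and the condition holds if $n\geq2$. If $n=1$, then \eqref{matching} shows that $\mu_X$ is trivial at $p$, and that $|\mu^\circ_X(d)|=0$ for every non-constant $d$. This contradicts Lemma \ref{lemma: size one} for $X$.
\end{proof}

\subsection{The group of outer automorphisms}

\begin{thm}\label{thm: main}
There is a unique homomorphism $Q\colon G\to\Out(D)$ which sends each elementary transformation to the class of the automorphism of $D$ given by the same formula. It is surjective, and its kernel is the normal closure of
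\[
\tau\colon x\mapsto x,\quad y\mapsto y+\frac1x .
\]
\end{thm}
\begin{proof}
Define $Q(\cl(W))$ to be the class of $\qu(W)$. By Corollary \ref{cor: generators} this covers all of $G$. If $\cl(W)=\cl(U)$, then $\qu(WU^{-1})$ is inner by Proposition \ref{prop: relations}, so $Q$ is well defined. It is a homomorphism by construction. Uniqueness and surjectivity follow from Corollary \ref{cor: generators}. By Lemma \ref{lemma: centralizer}, $\tau$ lies in the kernel.

Conversely, suppose that $\qu(W)$ is inner, and let $W'$ be given by Proposition \ref{prop: alignment}. Then $\cl(W')\equiv\cl(W)$ modulo $\langle\!\langle\tau\rangle\!\rangle$, and $\qu(W')$ is inner. So $P^{W'}\cong P$, and the matching classical pencil $L^{W'}$ is $L$. By Lemma \ref{lemma: rank zero}, $\cl(W')$ is a twist $T_r$. Since $Q(T_r)=1$, Lemma \ref{lemma: centralizer} shows that this twist is logarithmic. Hence $\cl(W)\in\langle\!\langle\tau\rangle\!\rangle$.
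\end{proof}

\begin{cor}\label{cor: not cremona}
The group $\Out(D)$ is not isomorphic to a subgroup of the plane Cremona group. In particular, it is not isomorphic to $G$.
\end{cor}
\begin{proof}
The image under $Q$ of the group of twists is $k(x)/\{g'/g\}$. The classes of $1/(2(x-p))$, $p\in k$, generate an infinite elementary abelian $2$-group. An elementary abelian $2$-subgroup of the plane Cremona group has rank at most four (\cite{Bea}).
\end{proof}

For $\hbar\in k^\times$ let $Q_\hbar\colon G\to\Out(D)$ be the homomorphism $\cl(W)\mapsto Q(\cl(W_\hbar))$. It is the composition of $Q$ with conjugation by a dilation, and corresponds to the commutation relation $[y,x]=\hbar$.

\begin{cor}\label{cor: residual}
The intersection of the kernels of the $Q_\hbar$, $\hbar\in k^\times$, is trivial.
\end{cor}
\begin{proof}
Let $\phi=\cl(W)$ lie in the intersection. Let $\Sigma$ be the finite set of residues which occur in the pencils $L^U$, where $U$ runs over the initial segments of $W$. If $\phi$ is a twist $T_r$, add to $\Sigma$ the residues of $r\,dx$. As $k$ is not a finite union of lines over $\mathbb{Q}$, we can choose $\hbar$ so that $\hbar^{-1}\Sigma$ contains no non-zero integer.

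All the pencils $L^{U_\hbar}$ are then aligned, so $L^{W_\hbar}$ matches $P^{W_\hbar}\cong P$. Hence $\phi$ is a twist $T_r$, and $T_{r/\hbar}$ is logarithmic. By the choice of $\hbar$ all residues of $r\,dx$ vanish, and therefore $r=0$.
\end{proof}

\subsection{Several variables}
Let $D_m$ be the $m$-th Weyl skew field and let $G_m$ be the group of birational symplectomorphisms of $T^*\Af^m$. Linear symplectic maps, birational changes of coordinates on $\Af^m$ and twists by closed rational one-forms act both on $T^*\Af^m$ and on $D_m$. As before, twists by logarithmic derivatives are inner on $D_m$. Our arguments are specific to $m=1$, and the following is not proved here for any $m\geq2$.

\begin{conj}
There is a surjective homomorphism $G_m\to\Out(D_m)$ which sends each transformation of these three kinds to the class of the corresponding automorphism of $D_m$.
\end{conj}

\end{document}
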